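\documentclass{svjour3}
\smartqed
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Validity and failure of the Euler--Lagrange equation for convex
integral functionals without qualification conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Euler--Lagrange equation without qualification conditions}
\institute{}
\maketitle

\begin{abstract}
We ask whether every minimizer of $I(u):=\int_\Omega F(\nabla u)\,dx$, where
$F:\R^{m\times n}\to[0,\infty)$ is convex, solves the Euler--Lagrange
equation when the boundary datum is only known to have finite energy. The
answer is negative, even for real-analytic strictly convex integrands, and we
locate the growth at which the equation is lost. Let $F(\xi)\ge|\xi|^p$ with
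$p>1$. For $p<n-1$, growth of order $q$ guarantees that minimizers are energy
solutions exactly when $1/p-1/q\le1/(n-1)$. For $p>n-1$, growth of order
$\exp(|\xi|^\gamma)$ guarantees the equation when $\gamma<p/(n-1)$, and does
not when $\gamma>p/(n-1)$ and $m\ge4$. The positive results need no
differentiability. They come from an optimality condition, obtained by
finite-dimensional reduction, that holds for every minimizer.
\end{abstract}

\section{Introduction}

Many models in continuum mechanics and optimal control lead to the
minimization of a functional
\begin{equation}\label{I}
 u\in g+W^{1,1}_0(\Omega;\R^m)\;\mapsto\;I(u):=\int_\Omega F(\nabla u(x))\,dx,
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $F$ is convex and finite, and
$I(g)<\infty$. For a superlinear integrand the direct method gives a
minimizer $u$. To study it, one usually passes to the Euler--Lagrange
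equation, which asks for a stress field $\sigma$ such that
\begin{equation}\label{EL}
 \sigma\in L^1_{\rm loc}(\Omega),\qquad
 \sigma(x)\in\partial F(\nabla u(x))\ \text{ a.e.},\qquad \dv\sigma=0 .
\end{equation}

If $F$ is smooth and $|F'|\le C(1+F)$, then \eqref{EL} follows by
differentiating under the integral sign. A general convex function satisfies
no such bound, even when it grows polynomially. A smooth perturbation of $u$,
however small, may then have infinite energy, and the classical argument
breaks down. For integrands that also depend on $x$ and $u$, Ball and Mizel
\cite{BM} showed that the equation can indeed fail. For the autonomous convex
functional \eqref{I}, the results known to us are all positive.

In the scalar case, the inclusion \eqref{EL} for nonsmooth integrands was
studied by Cellina and Mazzola \cite{CM} and by Bonfanti and Cellina
\cite{BC}, under growth restrictions. Degiovanni and Marzocchi \cite{DM} and
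Bonfanti, Cellina and Mazzola \cite{BCM} allowed very fast growth, at the
price of a local boundedness hypothesis on the datum or on the minimizer.
For systems, Marcellini \cite{M96} obtained regularity, and with it the
equation, for a large class of fast growing radial integrands. The most
general results are those of Carozza, Kristensen and Passarelli di Napoli
\cite{CKP}, extended by Koch and Kristensen \cite{KK}. For differentiable
superlinear convex integrands, with no upper growth bound, they establish
\eqref{EL} together with the integrability of $F^*(\sigma)$, provided that
\begin{equation}\label{QC}
 F(s\nabla g)\in L^1(\Omega)\quad\text{for some }s>1 .
\end{equation}

Condition \eqref{QC} is a qualification condition of Slater type. It plays no
role in the existence theory, and it cannot be checked for a local minimizer,
whose only available boundary datum is the minimizer itself. This leaves the
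basic question of whether \eqref{EL} holds for \emph{every} minimizer of
\eqref{I}. To our knowledge the question has remained open, and the purpose
of this paper is to answer it.

Our starting point is the work of Correa, Hantoute and P\'erez-Aros
\cite{CHP} on integral functions $I_f=\int_Tf_t\,d\mu$ defined on a locally
convex space. Their idea is to restrict $I_f$ to the span of a
finite-dimensional section of its domain. There the domain has interior
points, so the classical rule \cite{IL,R71}
\begin{equation}\label{rule}
 \partial I_f(x)=\int_T\partial f_t(x)\,d\mu(t)+N_{\dom I_f}(x)
\end{equation}
applies without any further hypothesis. One then intersects over all the
sections. We apply this reduction to the variations of $u$ that have finite
energy. It gives a single selection $\sigma$ of $\partial F(\nabla u)$ which
satisfies a variational inequality against all of them
(Theorem~\ref{main}). The Euler--Lagrange equation thus becomes a question
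about the domain of $I$. It holds near a point as soon as $u$ can be made
Lipschitz there at finite cost.

We then determine when this is possible, and show that the equation itself
can fail when it is not. Suppose that $F(\xi)\ge|\xi|^p$ with $p>1$. If
$p<n-1$, put $p^*:=(n-1)p/(n-1-p)$. We prove that
\begin{equation}\label{poly}
 F(\xi)\le C(1+|\xi|^q),\qquad q\le p^*,
\end{equation}
implies \eqref{EL} with $F^*(\sigma)\in L^1_{\rm loc}$. This conclusion can
fail for every $q>p^*$, and \eqref{EL} itself can fail for every $q>p^*+1$,
already for scalar problems. If $p>n-1$, scalar minimizers always solve
\eqref{EL}, while for systems we obtain \eqref{EL} under the condition
\begin{equation}\label{expo}
 F(\xi)\le C\exp(|\xi|^\gamma),\qquad \gamma<\frac{p}{n-1}.
\end{equation}
For $m\ge4$ and every $\gamma>p/(n-1)$ there is a counterexample, in all
dimensions $n\ge2$. In the counterexamples $F$ is real-analytic, and the
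obstruction is shared by all maps of finite energy with the given boundary
values. In particular, \eqref{QC} cannot be weakened to $s=1$.

Section~\ref{S2} fixes the notation and Section~\ref{S3} collects the tools
that we use. Section~\ref{S4} contains the general optimality condition and
the validity results (Theorems~\ref{main} and~\ref{valid}). The
counterexamples are constructed in Section~\ref{S5} (Theorem~\ref{fail}), and
the resulting thresholds are stated in Corollary~\ref{sharp}.

\section{Notation}\label{S2}

Throughout, $n\ge2$, $m\ge1$, and $\Omega\subset\R^n$ is a nonempty bounded
open set. The space $\M:=\R^{m\times n}$ carries the Euclidean product
$\xi\cdot\zeta$ and the norm $|\xi|$. The divergence of an $\M$-valued field
is taken row by row, in the sense of distributions. We write $B_r$ for the
open ball of radius $r$ centered at the origin, $|E|$ for the Lebesgue
measure of $E$, $\mathbf 1_E$ for its characteristic function, and
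$s_+:=\max\{s,0\}$. The letters $c$ and $C$ denote positive constants that
may change from line to line.

The integrand $F:\M\to[0,\infty)$ is always convex. Its subdifferential is
$\partial F$ and its conjugate is $F^*$, so that
\begin{equation}\label{FY}
 F^*(\zeta)=\zeta\cdot\xi-F(\xi)\qquad\text{for }\zeta\in\partial F(\xi).
\end{equation}
The normal cone to a convex set $A$ at $x$ is $N_A(x)$. For
$u\in W^{1,1}(\Omega;\R^m)$ with $I(u)<\infty$, the convex set of
\emph{variations of finite energy} is
\[
 \mathcal D(u):=\{\varphi\in W^{1,1}_0(\Omega;\R^m):I(u+\varphi)<\infty\}.
\]
We denote by $\mathcal S(u)$ the set of measurable maps $\sigma:\Omega\to\M$
with $\sigma\in\partial F(\nabla u)$ almost everywhere.

Finally, we fix a nonnegative $\vartheta\in C_c^\infty(B_1)$ with integral
one, and set $u_h(x):=\int\vartheta(z)u(x+hz)\,dz$ for $h>0$.

\section{Preliminary results}\label{S3}

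The following terminology is a local version of the one in \cite{CKP,KK}.

\begin{definition}
Let $u\in W^{1,1}(\Omega;\R^m)$ with $I(u)<\infty$.

(i) $u$ is a \emph{minimizer} if $I(u)\le I(u+\varphi)$ for all
$\varphi\in W^{1,1}_0(\Omega;\R^m)$.

(ii) $u$ is an \emph{extremal} if some $\sigma$ satisfies \eqref{EL}.

(iii) $u$ is an \emph{energy extremal} if some $\sigma$ satisfies \eqref{EL}
and $F^*(\sigma)\in L^1_{\rm loc}(\Omega)$.
\end{definition}

We shall use \eqref{rule} in the form below. It is the case $\varepsilon=0$,
in finite dimension, of the main theorem of \cite{CHP}; see also
\cite{IL,R71}.

\begin{proposition}\label{findim}
Let $L$ be a finite-dimensional space and let
$f:\Omega\times L\to[0,\infty)$ be measurable in the first variable andconvex in the second. Put $I_f:=\int_\Omega f(x,\cdot)\,dx$, and assume that
$\dom I_f$ contains $0$ and spans $L$. Then every element of
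$\partial I_f(0)$ belongs to $\int_\Omega\ell(x)\,dx+N_{\dom I_f}(0)$ for
some integrable $\ell:\Omega\to L^*$ with
$\ell(x)\in\partial f(x,\cdot)(0)$ a.e.
\end{proposition}

We also use the fact that a multifunction from $\Omega$ to $\M$ with nonempty
values and measurable graph has a Lebesgue measurable selection
\cite[Theorem III.22]{CV}. In particular, $\mathcal S(u)\neq\emptyset$. The
next result serves only to make our counterexamples smooth.

\begin{proposition}\label{azagra}
{\rm\cite{Az}} For every convex $G_0:\M\to\R$ there is a real-analytic convex
function $G$ such that $G_0\le G\le G_0+1$ on $\M$.
\end{proposition}

The last tool describes mollification on well-chosen spheres.

\begin{lemma}\label{good}
Let $p>n-1$, $\kappa:=(n-1)/p$ and $u\in W^{1,p}(B_{2r_0};\R^m)$. There are a
set $E\subset(r_0/2,r_0)$ of positive measure and a constant $C$ such that,
for almost every $x$ with $|x|\in E$ and all $0<h\le r_0$,
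\[
 |\nabla u_h(x)|+|\partial_hu_h(x)|\le Ch^{-\kappa},\qquad
 |u_h(x)-u(x)|\le Ch^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $e(r):=\int_{\partial B_r}|\nabla u|^p$ for $0<r<2r_0$, and $e(r):=0$
otherwise. Since $e\in L^1(\R)$, its Hardy--Littlewood maximal function is
finite almost everywhere. Hence it is bounded on some set
$E\subset(r_0/2,r_0)$ of positive measure. For $|x|\in E$ we obtain
\[
 h^{-n}\int_{x+B_h}|\nabla u|^p\le h^{-n}\int_{|x|-h}^{|x|+h}e(r)\,dr
 \le Ch^{1-n}.
\]
Both $|\nabla u_h(x)|$ and $|\partial_hu_h(x)|$ are at most
$Ch^{-n}\int_{x+B_h}|\nabla u|$, so H\"older's inequality gives the first
estimate. As $\kappa<1$, the second follows at every Lebesgue point of $u$ by
integrating $\partial_hu_h$ from $0$ to $h$.\qed
\end{proof}

\section{Optimality conditions via finite-dimensional reduction}\label{S4}

We begin with a characterization of minimizers that involves no hypothesis on
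the growth of $F$, on its differentiability, or on the boundary values.

\begin{theorem}\label{main}
Let $u\in W^{1,1}(\Omega;\R^m)$ with $I(u)<\infty$. Then $u$ is a minimizer
if and only if there is $\sigma\in\mathcal S(u)$ such that
\begin{equation}\label{VI}
 \sigma\cdot\nabla\varphi\in L^1(\Omega)\quad\text{and}\quad
 \int_\Omega\sigma\cdot\nabla\varphi\,dx\ge0
 \qquad\text{for all }\varphi\in\mathcal D(u).
\end{equation}
\end{theorem}

\begin{proof}
For $\sigma\in\mathcal S(u)$ and $\varphi\in\mathcal D(u)$ we have
\begin{equation}\label{upper}
 \sigma\cdot\nabla\varphi\le F(\nabla u+\nabla\varphi)-F(\nabla u)
 \in L^1(\Omega).
\end{equation}
This proves that \eqref{VI} is sufficient. It also shows that
$\int_\Omega\sigma\cdot\nabla\varphi$ is well defined in $[-\infty,\infty)$.
Now let $u$ be a minimizer, and set
\[
 \mathcal S_\varphi:=\Big\{\sigma\in\mathcal S(u):
 \int_\Omega\sigma\cdot\nabla\varphi\,dx\ge0\Big\},\qquad
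 \varphi\in\mathcal D(u).
\]
We have to show that these sets have a common element.

Consider first finitely many $\varphi_1,\dots,\varphi_d\in\mathcal D(u)$, and
let $L$ be their span. Fix representatives of the gradients of a basis of
$L$, and define
\[
 f(x,\varphi):=F(\nabla u(x)+\nabla\varphi(x)),\qquad \varphi\in L .
\]
Then $\dom I_f=L\cap\mathcal D(u)$ contains $0$ and spans $L$, and
$0\in\partial I_f(0)$ by minimality. Proposition~\ref{findim} provides an
integrable selection $\ell(x)\in\partial f(x,\cdot)(0)$ with
$-\int_\Omega\ell\in N_{\dom I_f}(0)$. In particular,
\[
 \int_\Omega\langle\ell(x),\varphi_i\rangle\,dx\ge0,\qquad i=1,\dots,d .
\]
Since $F$ is finite, the chain rule for subdifferentials shows that the set
\[
 \{\zeta\in\partial F(\nabla u(x)):
 \zeta\cdot\nabla\varphi_i(x)=\langle\ell(x),\varphi_i\rangle,\ i=1,\dots,d\}
\]
is nonempty for almost every $x$. This multifunction has a measurable graph,
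and any of its measurable selections lies in
$\mathcal S_{\varphi_1}\cap\dots\cap\mathcal S_{\varphi_d}$.

It remains to intersect over all $L$. Let
$\omega(x):=1+\max_{|\zeta|\le1}F(\nabla u(x)+\zeta)$. As $F\ge0$, every
$\sigma\in\mathcal S(u)$ satisfies $|\sigma|\le\omega$. Thus the convex sets
$\{\sigma/\omega:\sigma\in\mathcal S_\varphi\}$ are bounded in
$L^2(\Omega;\M)$. They are also closed. Indeed, a convergent sequence has a
subsequence that converges almost everywhere, the sets
$\partial F(\nabla u(x))$ are closed, and Fatou's lemma applies because of
\eqref{upper}. So these sets are weakly compact, and we have just seen that
they have the finite intersection property. Their intersection is therefore
nonempty.\qed
\end{proof}

The inequality \eqref{VI} turns into an equation wherever one competitor of
finite energy is Lipschitz.

\begin{corollary}\label{crit}
Let $\sigma\in\mathcal S(u)$ satisfy \eqref{VI}, and let $O\subset\Omega$ be
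open. If $\nabla(u+\varphi_0)$ is bounded on $O$ for some
$\varphi_0\in\mathcal D(u)$, then $\sigma$ and $F^*(\sigma)$ are locally
integrable in $O$, and $\dv\sigma=0$ in $O$.
\end{corollary}

\begin{proof}
Let $\psi\in C_c^\infty(O;\R^m)$. Since $F$ is bounded on bounded sets,
$\varphi_0+\tau\psi\in\mathcal D(u)$ for all $\tau\in\R$. By \eqref{VI},
$\sigma\cdot\nabla\psi$ is integrable and
\[
 \int_\Omega\sigma\cdot\nabla\varphi_0\,dx
 +\tau\int_\Omega\sigma\cdot\nabla\psi\,dx\ge0\qquad\text{for all }\tau\in\R .
\]
Hence $\int_\Omega\sigma\cdot\nabla\psi=0$. We may choose $\psi$ to coincide
with any linear map on a given compact subset of $O$, so
$\sigma\in L^1_{\rm loc}(O)$. Finally,
$\sigma\cdot\nabla u=\sigma\cdot\nabla(u+\varphi_0)-\sigma\cdot\nabla\varphi_0$
is locally integrable in $O$, and so is $F^*(\sigma)$ by \eqref{FY}.\qed
\end{proof}

\begin{remark}
If $F$ is differentiable, then $\sigma=F'(\nabla u)$ and \eqref{VI} follows
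from monotone convergence. In general it matters that Theorem~\ref{main}
gives one selection for all variations. Divergence-free selections found on
different balls could not be joined by a partition of unity.
\end{remark}

We now construct the competitors required by Corollary~\ref{crit}. The
cut-off functions vary only on well-chosen spheres, a device taken from
\cite{BS,KRS}. Case (iii) below is essentially the truncation argument known
for locally bounded scalar problems \cite{DM,BCM}, and is included for
comparison.

\begin{theorem}\label{valid}
Let $p\ge1$ and let $u\in W^{1,p}_{\rm loc}(\Omega;\R^m)$ be a minimizer.
Then $u$ is an energy extremal in each of the following cases.

{\rm(i)} $F(\xi)\le C(1+|\xi|^q)$, where $1\le q<\infty$ and
$1/p-1/q\le1/(n-1)$.

{\rm(ii)} $p>n-1$ and $F(\xi)\le C\exp(|\xi|^\gamma)$, where
$0<\gamma<p/(n-1)$.

{\rm(iii)} $m=1$, and either $p>n-1$ or $n=2$.
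\end{theorem}

\begin{proof}
Let $\sigma$ be given by Theorem~\ref{main}. Take a point of $\Omega$, which
we may assume to be the origin, and $r_0\le1$ with
$\overline{B_{2r_0}}\subset\Omega$. By Corollary~\ref{crit}, it suffices to
find $\varphi_0\in\mathcal D(u)$ such that $v:=u+\varphi_0$ has a bounded
gradient near the origin. Recall that the trace of $u$ on $\partial B_r$
belongs to $W^{1,p}(\partial B_r)$ for almost every $r<r_0$.

(i) The Sobolev embedding on spheres gives a set $E\subset(r_0/2,r_0)$ of
positive measure on which $r\mapsto\int_{\partial B_r}|u|^q$ is bounded. Put
\[
 \zeta(x):=\frac{|E\cap(|x|,\infty)|}{|E|},\qquad \eta:=\zeta^q,\qquad
 v:=(1-\eta)u .
\]
Then $v-u\in W^{1,1}_0$ and $v=0$ on $B_{r_0/2}$. Where $\eta>0$, convexity
yields
\[
 F(\nabla v)\le(1-\eta)F(\nabla u)
 +\eta F\Big(-u\otimes\frac{\nabla\eta}{\eta}\Big)
 \le F(\nabla u)+C+C|u|^q|\nabla\zeta|^q .
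\]
The last term is integrable, because $|\nabla\zeta|=\mathbf 1_E(|x|)/|E|$
almost everywhere. On the set $\{\eta=0\}$ we have $\nabla v=\nabla u$ almost
everywhere. Hence $I(v)<\infty$.

(ii) Let $\kappa$ and $E$ be as in Lemma~\ref{good}, and choose $\alpha$ with
$\gamma\kappa<\alpha<1$. Define
\[
 \rho(x):=|E\cap(|x|,\infty)|^{1/(1-\alpha)} .
\]
This function is Lipschitz, does not exceed $r_0/2$, and equals a constant
$\rho_0>0$ on $B_{r_0/2}$. The set $O:=\{\rho>0\}$ is a ball contained in
$B_{r_0}$. On $O$ we put
\[
 \eta:=\exp(\rho_0^{-\alpha}-\rho^{-\alpha}),\qquad
 \bar u(x):=u_{\rho(x)}(x),\qquad \varphi_0:=\eta(\bar u-u),
\]
and we extend $\eta$ and $\varphi_0$ by zero. Note that $0\le\eta\le1$, and
that $\eta\rho^{-j}$ is bounded on $O$ for every $j$. Almost everywhere in
$O$,
\[
 |\nabla\rho|=\frac{\rho^\alpha}{1-\alpha}\,\mathbf 1_E(|x|),\qquad
 \frac{|\nabla\eta|}{\eta}=\frac{\alpha}{(1-\alpha)\rho}\,\mathbf 1_E(|x|),
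\]
and
\[
 \nabla v=(1-\eta)\nabla u+\eta\,\Xi,\qquad
 \Xi:=\nabla\bar u+(\bar u-u)\otimes\frac{\nabla\eta}{\eta}.
\]
Here $\nabla\bar u=\nabla u_h+\partial_hu_h\otimes\nabla\rho$, evaluated at
$h=\rho(x)$.

If $|x|\in E$, Lemma~\ref{good} bounds both terms of $\Xi$ by
$C\rho^{-\kappa}$. Since $\gamma\kappa<\alpha$, we get
\[
 \eta F(\Xi)\le C\exp\big(-\rho^{-\alpha}+C\rho^{-\gamma\kappa}\big)\le C .
\]
If $|x|\notin E$, then $\Xi=(\nabla u)_h$ with $h=\rho(x)$. Thus
$|\Xi|\le C\rho^{-n}$, and Jensen's inequality gives
\[
 \eta F(\Xi)\le C\eta\rho^{-n}I(u)\le C .
\]
By convexity, $F(\nabla v)\le F(\nabla u)+C$ on $O$.

To see that $\varphi_0\in W^{1,1}_0$, consider the maps
$(\eta-\varepsilon)_+(\bar u-u)$ for $\varepsilon>0$. They belong to
$W^{1,1}$ and have compact support in $O$. By the estimates above, they and
their gradients are dominated by $C+|u|+|\nabla u|$. So they converge to
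$\varphi_0$ in $W^{1,1}$ as $\varepsilon\to0$. Therefore
$\varphi_0\in\mathcal D(u)$, and $v=u_{\rho_0}$ is smooth on $B_{r_0/2}$.

(iii) The Sobolev embedding on spheres gives $r<r_0$ such that the trace of
$u$ on $\partial B_r$ is bounded, say by $K$. Let
$\psi(x):=2K(|x|-r/2)_+/r$. Define $v:=\max\{-\psi,\min\{u,\psi\}\}$ in
$B_r$, and $v:=u$ elsewhere. Then $v-u\in W^{1,1}_0$ and $v=0$ on $B_{r/2}$.
Almost everywhere, $\nabla v$ equals $\nabla u$ or $\pm\nabla\psi$, so
$I(v)<\infty$.\qed
\end{proof}

\section{Failure of the Euler--Lagrange equation}\label{S5}

In this section we show that the exponents in \eqref{poly} and \eqref{expo}
cannot be increased. We assume that $0\in\Omega$, and write
$x=(t,x')\in\R\times\R^{n-1}$. The \emph{axis} is the line $\{x'=0\}$. We fix
$D>0$ such that $\Omega$ lies in the slab $\Sigma:=\{|t|<D\}$.

\begin{theorem}\label{fail}
Let $p>1$. In each of the cases below there are a real-analytic integrand
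$F$, with positive definite Hessian and $F(\xi)\ge|\xi|^p$, and a datum
$g\in W^{1,p}(\Omega;\R^m)$ with $I(g)<\infty$. The stated conclusion holds
for every $w\in g+W^{1,1}_0(\Omega;\R^m)$ with $I(w)<\infty$ and every open
set $O\subset\Omega$ that meets the axis.

{\rm(i)} If $p<n-1$ and $q>p^*$, then $F(\xi)\le C(1+|\xi|^q)$ and
$F^*(F'(\nabla w))\notin L^1(O)$.

{\rm(ii)} If $p<n-1$ and $q>p^*+1$, then $F(\xi)\le C(1+|\xi|^q)$ and
$F'(\nabla w)\notin L^1(O)$.

{\rm(iii)} If $p>n-1$, $\gamma>p/(n-1)$ and $m\ge4$, then
$F(\xi)\le C\exp(|\xi|^\gamma)$, the datum $g$ is continuous, and
$F'(\nabla w)\notin L^1(O)$.

Problem \eqref{I} has a unique minimizer. It is not an energy extremal in
case {\rm(i)}, and it is not an extremal in cases {\rm(ii)} and {\rm(iii)}.
\end{theorem}

The datum will be a sum of maps carried by thin tubes that accumulate at the
axis. In each tube the gradient saturates a convex constraint, and a
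divergence-free field prevents competitors from relaxing it. In the language
of \eqref{rule}, this field is normal to the constraint set.

We call $\Gamma:\M\to[0,\infty)$ a \emph{gauge} if it is sublinear and there
are an orthogonal projection $\Pi$ of $\M$ and a constant $C_0$ such that
\begin{equation}\label{gauge}
 C_0^{-1}|\Pi\xi|\le\Gamma(\xi)=\Gamma(\Pi\xi)\le C_0|\xi|
 \qquad\text{for all }\xi\in\M .
\end{equation}

\begin{definition}\label{tube}
A \emph{rigid tube} for $\Gamma$, of level $R$, width $r$ and amplification
$\Lambda\ge1$, consists of a set $T=(-D,D)\times P$, a Lipschitz map
$V:\Sigma\to\R^m$, a field $S\in L^\infty(\Sigma;\M)$ and a weight
$\mu\in L^\infty(\Sigma)$, with the following properties.

(a) $P$ is an open subset of $(-7r,7r)^{n-1}$ with $|P|\ge r^{n-1}$, and
$V=0$ for $x'\notin(-7r,7r)^{n-1}$.

(b) $1\le\mu\le\Lambda$ on $T$, while $\mu=0$ and $S=0$ outside $T$.

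(c) $\dv S=0$ in $\Sigma$.

(d) Almost everywhere, $\Gamma(\nabla V)\le R$, $S\cdot\nabla V=R\mu$, and
$S\cdot\xi\le\mu\Gamma(\xi)$ for all $\xi\in\M$.
\end{definition}

The next result converts a family of rigid tubes into a counterexample.

\begin{proposition}\label{assemble}
Let $p>1$, $\nu>1$, $\iota\in\{0,1\}$, and let $\Psi:[0,\infty)\to[0,\infty)$
be nondecreasing. Suppose that, for a fixed gauge $\Gamma$ and all large $R$,
there is a rigid tube of level $R$, width $R^{-\nu/(n-1)}$ and amplification
$\Lambda_R$, whose map $V_R$ satisfies
\[
 \|V_R\|_{W^{1,p}(\Sigma)}\to0,\qquad
 \Lambda_RR^{\nu-\iota}=o(\Psi(R))\qquad\text{as }R\to\infty .
\]
Then there are a real-analytic $F$ with positive definite Hessian and
\begin{equation}\label{growth}
 |\xi|^p\le F(\xi)\le(1+|\xi|^2)^{p/2}+1+2C_0|\xi|\,\Psi(2C_0|\xi|),
\end{equation}
and a datum $g\in W^{1,p}(\Omega;\R^m)$ with $I(g)<\infty$, such that for all
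$w$ and $O$ as in Theorem~\ref{fail}
\[
 F'(\nabla w)\notin L^1(O)\ \text{ if }\iota=0,\qquad
 F^*(F'(\nabla w))\notin L^1(O)\ \text{ if }\iota=1 .
\]
\end{proposition}

\begin{proof}
We first define $F$ and $g$. For levels $R_k\ge1$, $k\ge1$, put
$r_k:=R_k^{-\nu/(n-1)}$, $\Lambda_k:=\Lambda_{R_k}$ and
\[
 \delta_k:=4^{-k}R_k^{\iota},\qquad a_k:=2^kR_k^{\nu-\iota},\qquad
 b_k:=8^k\Lambda_kR_k^{\nu-\iota}.
\]
Then $\delta_k\le R_k/4$, $a_k\le b_k$, and
\begin{equation}\label{ab}
 a_k\delta_k=2^{-k}R_k^\nu,\qquad b_k\delta_k=2^k\Lambda_kR_k^\nu .
\end{equation}
We choose the levels one after another, so large that $R_{k+1}\ge4R_k$ and
\begin{gather*}
 7r_k<2^{-k-2},\qquad \|V_{R_k}\|_{W^{1,p}(\Sigma)}\le2^{-k},\qquad
 a_k\delta_k\ge16,\\
 b_k\le2^{-k}\Psi(R_k),\qquad R_k^{1-\nu}\sum_{j<k}b_j\le2^{-k}.
\end{gather*}
Let $(T_k,V_k,S_k,\mu_k)$ be the tube of level $R_k$, translated by $2^{-k}$
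in the direction of the second coordinate. The $k$-th tube lies in a cylinder
of half-width $7r_k$, and these cylinders are pairwise disjoint. The series
$g:=\sum_kV_k$ converges in $W^{1,p}$. Its gradient is $\nabla V_k$ on the
$k$-th cylinder and vanishes almost everywhere outside the cylinders. Define
\[
 \Phi(s):=\sum_{k\ge1}\big(a_k(s-R_k+\delta_k)_++b_k(s-R_k)_+\big),
 \qquad s\ge0 .
\]
The sum is locally finite, and $\Phi$ is convex and nondecreasing. Moreover,
\[
 \Phi(s)\le2s\sum_{R_k\le2s}b_k\le2s\,\Psi(2s).
\]
By Proposition~\ref{azagra} there is a real-analytic convex $G$ with
$\Phi\circ\Gamma\le G\le\Phi\circ\Gamma+1$. The integrand
\[
 F(\xi):=(1+|\xi|^2)^{p/2}+G(\xi)
\]
has a positive definite Hessian and satisfies \eqref{growth}. The terms of
$\Phi$ with index larger than $k$ vanish at $R_k$, so
\[
 R_k^{-\nu}\Phi(R_k)\le R_k^{-\nu}\Big(a_k\delta_k+2R_k\sum_{j<k}b_j\Big)
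 \le3\cdot2^{-k}.
\]
The $k$-th cylinder has measure $CR_k^{-\nu}$ in $\Sigma$, and
$\Gamma(\nabla g)\le R_k$ on it. Hence $I(g)<\infty$.

Next, let $w\in g+W^{1,1}_0$ have finite energy. We show that
$\Gamma(\nabla w)$ is close to $R_k$ on most of $T_k\cap\Omega$. Since $S_k$
is bounded and divergence-free, (d) gives
\[
 \int_\Omega\mu_k\Gamma(\nabla w)\ge\int_\Omega S_k\cdot\nabla w
 =\int_\Omega S_k\cdot\nabla g=R_k\int_\Omega\mu_k .
\]
Thus the negative part of $\mu_k(\Gamma(\nabla w)-R_k)$ has integral at most
that of the positive part. Using (b), the inequality
$F\ge b_k(\Gamma-R_k)_+$ and \eqref{ab}, we obtain
\[
 \int_{T_k\cap\Omega}|\Gamma(\nabla w)-R_k|
 \le2\Lambda_k\int_\Omega(\Gamma(\nabla w)-R_k)_+
 \le\frac{2\Lambda_kI(w)}{b_k}=2^{1-k}I(w)\,\delta_kR_k^{-\nu}.
\]
If $O$ meets the axis, then $|T_k\cap O|\ge cR_k^{-\nu}$ for large $k$, with
$c$ independent of $k$. By Chebyshev's inequality, the sets
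\[
 A_k:=\{x\in T_k\cap O:|\Gamma(\nabla w(x))-R_k|\le\delta_k/2\}
\]
therefore satisfy
\begin{equation}\label{Ak}
 |A_k|\ge\tfrac12cR_k^{-\nu}\qquad\text{for all large }k .
\end{equation}

Finally, we estimate the stress on $A_k$. Let $\xi\in\M$ be such that
$s:=\Gamma(\xi)$ satisfies $|s-R_k|\le\delta_k/2$, and put
$\tau:=\delta_k/(4R_k)$. Then $R_k/2\le s\le2R_k$ and
$(1-\tau)s\ge R_k-\delta_k$. Let $\zeta$ be either $\xi$ or $\Pi\xi$. In both
cases $|\xi-\tau\zeta|\le|\xi|$ and $\Gamma(\xi-\tau\zeta)=(1-\tau)s$. By
convexity,
\begin{align*}
 \tau F'(\xi)\cdot\zeta&\ge F(\xi)-F(\xi-\tau\zeta)
 \ge\Phi(s)-\Phi((1-\tau)s)-1\\
 &\ge a_k\tau s-1\ge\frac{a_k\delta_k}{8}-1\ge\frac{a_k\delta_k}{16}.
\end{align*}
So $F'(\xi)\cdot\zeta\ge a_kR_k/4$. The choice $\zeta=\Pi\xi$, together with
\eqref{gauge}, gives $|F'(\xi)|\ge a_k/(8C_0)$. Combining these bounds with
\eqref{Ak}, we find for large $k$
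\[
 \int_{A_k}|F'(\nabla w)|\ge c\,2^kR_k^{-\iota},\qquad
 \int_{A_k}F'(\nabla w)\cdot\nabla w\ge c\,2^kR_k^{1-\iota}.
\]
If $\iota=0$, the first integral tends to infinity. If $\iota=1$, the second
one does, and we conclude by \eqref{FY} and $I(w)<\infty$.\qed
\end{proof}

It remains to construct the tubes. For $p<n-1$, it is enough to stretch a
thin fibre. This is the geometry of the unbounded minimizers of Giaquinta
\cite{Gi} and Marcellini \cite{M91}.

\begin{lemma}\label{scalar}
Let $m\ge1$, and let $\Gamma(\xi)$ be the norm of the first column of $\xi$.
For all $R>0$ and $0<r\le1$ there is a rigid tube of level $R$, width $r$ and
amplification $1$, with $\|V\|^p_{W^{1,p}(\Sigma)}\le CR^pr^{n-1-p}$.
\end{lemma}

\begin{proof}
The function $\Gamma$ is a gauge, with $\Pi$ the projection onto the first
column. Choose $\chi\in C_c^\infty((-2,2)^{n-1})$ with $0\le\chi\le1$ and
$\chi=1$ on $[-1,1]^{n-1}$. Set
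\[
 P:=(-r,r)^{n-1},\quad V:=Rt\,\chi(x'/r)\,e_1,\quad \mu:=\mathbf 1_T,\quad
 S:=\mathbf 1_T\,e_1\otimes e_1 .
\]
Properties (a)--(d) are immediate, and $|V|+|\nabla V|\le CR/r$.\qed
\end{proof}

For $p>n-1$ such a fibre is too expensive. We replace it with a map of small
amplitude that rotates along the tube, held in place by a field that grows
exponentially with $t$. The next lemma gives its planar profile. We identify
$\R^4$ with $\C^2$, using the real product $\re(\bar z_1z_2)$ on each factor,
and write $(t,y)$ for the points of $\R^2$.

\begin{lemma}\label{profile}
There are a bounded Lipschitz map $V^0:\R^2\to\R^4$ that vanishes for
$y\notin(0,2\pi)$, a field $S^0:\R^2\to\R^{4\times2}$ that is smooth for
$1<y<5$ and vanishes elsewhere, and a bounded function $B:(1,5)\to[0,\infty)$
with the following properties. We have $|S^0|\le Ce^t$ and $\dv S^0=0$ in
$\R^2$. Moreover, for all $x=(t,y)$ with $1<y<5$ and almost all
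$\tilde x\in\R^2$,
\begin{equation}\label{tight}
 S^0(x)\cdot\nabla V^0(\tilde x)\le S^0(x)\cdot\nabla V^0(x)=e^t(1+B(y)).
\end{equation}
\end{lemma}

\begin{proof}
Let $s:\R\to\R$ be smooth and nondecreasing, with $s=0$ near $1$ and
$s(y+1)=s(y)+\pi$. Put $U:=e^{-s}$ on $[1,3]$ and $U(y):=U(6-y)$ on $[3,5]$.
Since $s$ is constant near each integer, $U$ extends to a function in
$C_c^\infty((0,2\pi))$ with $0\le U\le1$. We can also arrange, for some
$\varepsilon\in(0,1/4)$, that $U=1$ within distance $2\varepsilon$ of the
points $1$ and $5$. On $[1,5]$ we have $U>0$, and we write
$U^{z}:=e^{z\log U}$. The relation $e^{-is(y+1)}=-e^{-is(y)}$ gives
$\int_1^3U^i=\int_3^5U^i=0$. Hence the smooth function
\[
 h(y):=i\,U(y)^{-1-i}\int_1^yU(\tilde y)^{i}\,d\tilde y,\qquad 1\le y\le5,
\]
vanishes at both endpoints. It satisfies $(hU)'=i-ihU'$. For $y\in[1,5]$ and
$\tilde y\in[0,2\pi]$ define
\[
 Q(y,\tilde y):=-ih'(y)U(\tilde y)+(1-i)h(y)U'(\tilde y),\qquad
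 \beta(y):=\re\,(\partial_{\tilde y}Q)(y,y).
\]
Then $Q(y,y)=-i(hU)'+hU'=1$.

We claim that, for a sufficiently large constant $K$, the function
$B(y):=K(y-1)(5-y)$ satisfies
\begin{equation}\label{claim}
 |Q(y,\tilde y)|-1-\beta(y)\sin(\tilde y-y)
 \le B(y)\big(1-\cos(\tilde y-y)\big)
\end{equation}
on $[1,5]\times[0,2\pi]$. On this rectangle $|\tilde y-y|\le2\pi-1$, so
$1-\cos(\tilde y-y)\ge c(\tilde y-y)^2$. The left-hand side of \eqref{claim}
is at most
\[
 \tfrac12\big(|Q(y,\tilde y)|^2-1\big)-\beta(y)\sin(\tilde y-y).
\]
This function is smooth, and it vanishes on the diagonal together with its
derivative in $\tilde y$. By Taylor's formula it is at most
$C(\tilde y-y)^2$. This proves \eqref{claim} for
$y\in[1+\varepsilon,5-\varepsilon]$ and large $K$.

Now let $|y-y_0|\le\varepsilon$, where $y_0\in\{1,5\}$. Then
$h(y)=i(y-y_0)$ and $\beta(y)=0$, so that
\[
 |Q(y,\tilde y)|-1\le U(\tilde y)-1+\sqrt2\,|y-y_0|\,|U'(\tilde y)|
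 \le C|y-y_0|\,(\tilde y-y)^2 .
\]
In the last step we used that $U\le1$, and that $U'(\tilde y)=0$ for
$|\tilde y-y|\le\varepsilon$. Since $B(y)\ge K|y-y_0|$, the claim follows.

We now define $V^0=(V_1,V_2)$ and a stream function $\psi=(\psi_1,\psi_2)$ by
\begin{align*}
 V_1&:=e^{it}U(y),& V_2&:=i(1-e^{iy})&&\text{for }0<y<2\pi,\\
 \psi_1&:=e^{(1+i)t}\,\overline{h(y)},&
 \psi_2&:=e^{t+iy}\big(B(y)-i\beta(y)\big)&&\text{for }1<y<5,
\end{align*}
and extend them by zero. The map $V^0$ is bounded and Lipschitz. The map
$\psi$ is locally Lipschitz, because $h$, $B$ and $\beta$ vanish at $1$ and
$5$. Thus the field with columns
\[
 S^0:=(-\partial_y\psi,\ \partial_t\psi)
\]
is divergence-free in $\R^2$ and bounded by $Ce^t$. For $1<y<5$ and
$\tilde x=(\tilde t,\tilde y)$ with $0<\tilde y<2\pi$, we have
\[
 \nabla V_1(\tilde x)=e^{i\tilde t}\big(iU(\tilde y),U'(\tilde y)\big),\qquad
 \nabla V_2(\tilde x)=(0,e^{i\tilde y}),
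\]
and therefore
\[
 e^{-t}S^0(x)\cdot\nabla V^0(\tilde x)
 =\re\big(e^{i(\tilde t-t)}Q(y,\tilde y)\big)
 +B(y)\cos(\tilde y-y)-\beta(y)\sin(\tilde y-y).
\]
This equals $1+B(y)$ when $\tilde x=x$, and it never exceeds $1+B(y)$, by
\eqref{claim}. For $\tilde y\notin[0,2\pi]$ the gradient of $V^0$ vanishes,
and \eqref{tight} is clear.\qed
\end{proof}

\begin{lemma}\label{vector}
Let $m\ge4$. There is a gauge $\Gamma$ such that, for all $R>0$ and
$0<r\le1$, there is a rigid tube of level $R$, width $r$ and amplification
$Ce^{2D/r}$, with $|V|\le CRr$ and $|\nabla V|\le CR$.
\end{lemma}

\begin{proof}
Write $x=(t,y,z)$ with $z\in\R^{n-2}$. Choose
$\chi\in C_c^\infty((-2,2)^{n-2})$ with $0\le\chi\le1$ and $\chi=1$ on
$[-1,1]^{n-2}$; for $n=2$ the variable $z$ is absent and $\chi=1$. Put
\[
 P^1:=(1,5)\times(-1,1)^{n-2},\qquad V^1(x):=\chi(z)V^0(t,y).
\]
On $\R\times P^1$ let $S^1:=S^0(t,y)$ and $\mu^1:=e^t(1+B(y))$, and let both
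vanish elsewhere. Here $V^0$ and $S^0$ are completed with zero rows, and
$S^0$ also with zero columns. The columns of $S^1$ that correspond to $z$
vanish, so $\dv S^1=0$. As $0\le\chi\le1$, \eqref{tight} gives
\[
 S^1(x)\cdot\nabla V^1(\tilde x)\le S^1(x)\cdot\nabla V^1(x)=\mu^1(x)
\]
for all $x\in\R\times P^1$ and almost all $\tilde x$. Define
\[
 \Gamma(\xi):=\max\Big\{\frac{|\xi|}{\|\nabla V^1\|_\infty},\
 \sup_{x\in\R\times P^1}\frac{S^1(x)\cdot\xi}{\mu^1(x)}\Big\}.
\]
Since $|S^1|\le C\mu^1$, this is a gauge, with $\Pi$ the identity. By
construction, $\Gamma(\nabla V^1)\le1$ almost everywhere and
$S^1\cdot\xi\le\mu^1\Gamma(\xi)$. The required tube is given by $P:=rP^1$ and
\[
 V(x):=Rr\,V^1(x/r),\quad S(x):=e^{D/r}S^1(x/r),\quad
 \mu(x):=e^{D/r}\mu^1(x/r).
\]
Indeed, on $T$ we have $\mu=e^{(D+t)/r}(1+B(y/r))\in[1,Ce^{2D/r}]$, and the
other properties are preserved by the scaling.\qed
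\end{proof}

\medskip\noindent\emph{Proof of Theorem~\ref{fail}.}
Let $r:=R^{-\nu/(n-1)}$. In cases (i) and (ii) we use Lemma~\ref{scalar},
which gives
\[
 \|V_R\|^p_{W^{1,p}(\Sigma)}\le CR^{\,p-\nu(n-1-p)/(n-1)}.
\]
The right-hand side tends to zero when $\nu>p^*$. In case (i) we take
$\iota=1$ and $p^*<\nu<q$. In case (ii) we take $\iota=0$ and
$p^*<\nu<q-1$. In both cases Proposition~\ref{assemble} applies with
$\Psi(R)=R^{q-1}$. Since $q>p$, the bound \eqref{growth} yields
$F(\xi)\le C(1+|\xi|^q)$.

In case (iii) we choose $\nu$ and $\gamma'$ with
\[
 \frac p{n-1}<\frac\nu{n-1}<\gamma'<\gamma ,
\]
and use Lemma~\ref{vector}. Then
$\|V_R\|^p_{W^{1,p}(\Sigma)}\le CR^{p-\nu}\to0$ and
$\Lambda_R=C\exp(2DR^{\nu/(n-1)})$. Proposition~\ref{assemble} applies with
$\iota=0$ and $\Psi(R)=\exp(R^{\gamma'})$, and \eqref{growth} yields
$F(\xi)\le C\exp(|\xi|^\gamma)$. The maps $V_k$ that make up $g$ have
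disjoint supports, and $\|V_k\|_\infty\le CR_k^{1-\nu/(n-1)}\to0$. So their
series converges uniformly, and $g$ is continuous.

In all cases $F$ is strictly convex and superlinear, and the direct method
gives a unique minimizer $u$ in $g+W^{1,1}_0$. The only element of
$\mathcal S(u)$ is $F'(\nabla u)$, so the last assertion follows by taking
$w=u$ and a ball $O$ centered at the origin with closure in $\Omega$.\qed

\medskip
Theorems~\ref{valid} and~\ref{fail} together give the announced thresholds.

\begin{corollary}\label{sharp}
Let $\Omega\subset\R^n$ be any nonempty bounded open set.

{\rm(i)} Let $1<p<n-1$, $q\ge p$ and $m\ge1$. All minimizers of all convex
integrands with $|\xi|^p\le F(\xi)\le C(1+|\xi|^q)$ are energy extremals if
and only if $1/p-1/q\le1/(n-1)$.

{\rm(ii)} Let $p>n-1$ and $m\ge4$, and consider the convex integrands with
$|\xi|^p\le F(\xi)\le C\exp(|\xi|^\gamma)$. If $0<\gamma<p/(n-1)$, all their
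minimizers are energy extremals. If $\gamma>p/(n-1)$, one of them has a
minimizer that is not an extremal.

{\rm(iii)} For $m=1$, all minimizers of all finite convex integrands are
extremals if $n=2$, and this is false for every $n\ge3$.
\end{corollary}

\begin{example}
Let $n=2$, $m=4$ and $0<\varepsilon<2$. For every convex $F$ with
\[
 |\xi|^2\le F(\xi)\le C\exp(|\xi|^{2-\varepsilon}),
\]
all minimizers solve \eqref{EL}. If $2-\varepsilon$ is replaced with
$2+\varepsilon$, there are a real-analytic, uniformly convex $F$ and a
continuous datum for which the stress of the minimizer is not integrable near
any point of an interior segment.
\end{example}

\begin{remark}
The data in Theorem~\ref{fail} satisfy $F(s\nabla g)\in L^1(\Omega)$ for all
$s\in[0,1]$, by convexity. Hence the restriction $s>1$ in \eqref{QC} is
necessary for the results of \cite{CKP,KK}, even for their interior
conclusions. The minimizers of Theorem~\ref{fail} still satisfy \eqref{VI}.
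By Corollary~\ref{crit}, no map of finite energy with the same boundary
values is Lipschitz near a point of the axis.
\end{remark}

\section{Conclusions}

A minimizer of an autonomous convex integral functional need not solve the
Euler--Lagrange equation (Theorem~\ref{fail}). What holds in all cases is the
variational inequality of Theorem~\ref{main}, which we obtained through the
finite-dimensional reduction of \cite{CHP}. It yields the equation, with
locally integrable conjugate energy, under the growth conditions \eqref{poly}
and \eqref{expo}. The first of these is optimal for every $m$, and the
exponent in the second is optimal for $m\ge4$ (Corollary~\ref{sharp}).

Some borderline cases are not decided here. These are the endpoint
$\gamma=p/(n-1)$, the sharpness of \eqref{expo} for $m=2,3$, superpolynomial
growth when $p=n-1$, and the validity of \eqref{EL} alone, without the
condition on $F^*(\sigma)$, when $p^*<q\le p^*+1$. Our counterexamples are
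anisotropic, so they leave aside integrands that depend only on $|\xi|$.

\end{document}
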